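\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem*{MT}{Main Theorem}
\newtheorem*{LLN}{Uniform Law of Large Numbers}
\newtheorem*{BB}{Theorem}
\theoremstyle{definition}
\newtheorem{Example}{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\codim}{codim}

\title{Verbal equations in linear groups}
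\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated linear group in characteristic zero. We prove that, for almost every word $w$, each equation $w(x_1,\dots,x_n)=h$ has, up to conjugacy, only finitely many solutions in $\Gamma$ that generate a subgroup with semisimple Zariski closure, and all solutions of $w=1$ generate virtually solvable subgroups. We also show that test words, known for free and acylindrically hyperbolic groups, exist whenever $\Gamma$ has no non-trivial finite or abelian normal subgroups. These results are applied to random one-relator groups, systems of equations and verbally closed subgroups. The proof rests on a law of large numbers for the spectral radius that holds for all Zariski dense tuples of algebraic matrices of bounded degree at once.
\end{abstract}

\section{Introduction}

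A \emph{verbal equation} over a group $H$ is an equation $w(x_1,\dots,x_n)=h$, where $w$ belongs to the free group $F_n$ and $h\in H$.

A subgroup $H$ of a group $K$ is \emph{verbally closed} \cite{MR14} if all verbal equations over $H$ that are solvable in $K$ are solvable in $H$. It is \emph{algebraically closed} if the same holds for all finite systems of equations with coefficients in $H$. Mazhuga \cite{Maz17} calls $H$ \emph{strongly verbally closed} if the first property implies the second for every $K$.

The principal way to pass from one verbal equation to a system is to find a \emph{test word} for a tuple $a\in H^n$: a word $w$ such that all solutions of $w(x)=w(a)$ are conjugate to $a$. The following is known.
{\it
\begin{enumerate}
\item[\rm R1)] Test words for free groups were constructed by Ivanov \cite{Iv98} and Lee \cite{Lee02}. They underlie the description of verbally closed subgroups of free groups \cite{MR14} and the strong verbal closedness of many virtually free groups \cite{KM17} and of hyperbolic surface groups \cite{Maz17}.
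\item[\rm R2)] Bogopolski \cite{Bog18,Bog19} constructed test words for suitable tuples in acylindrically hyperbolic groups without non-trivial finite normal subgroups. He deduced that these groups are strongly verbally closed, and that a finite system of equations over such a group is equivalent to one equation.
\end{enumerate}
}
In all these works the solutions are controlled by negative curvature. This tool is not available for $\SL_3(\Z)$ or for a general linear group. There the solutions of a verbal equation are integral points on a variety of large dimension, and controlling them is a Diophantine problem. In this article we solve the finiteness problem for almost every word in every finitely generated linear group of characteristic zero. Among the consequences are the following.
{\it
\begin{enumerate}
\item[\rm C1)] For each $N$, almost every one-relator group has only virtually solvable images in $\GL_N(\Z)$.
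\item[\rm C2)] Let $H\le \GL_N(\CC)$ be finitely generated and have no non-trivial finite or abelian normal subgroups. Then every generating tuple of $H$ has a test word, with conjugation taken in an ambient semisimple group, and every system of equations over $H$ in finitely many unknowns is equivalent to one equation.
\end{enumerate}
}

The formulation of the main result needs two definitions. A set $W\subseteq F_n$ is \emph{generic} if the proportion of reduced words of length $L$ lying outside $W$ is $O(L^{-A})$ for every $A$. A property holds for \emph{almost every word} if it holds on a generic set. A subgroup of $\GL_N(\CC)$ is \emph{semisimple} if the identity component of its Zariski closure is semisimple. We identify a connected semisimple adjoint group $G$ with the identity component of its group $\Aut G$ of algebraic automorphisms.

\begin{MT}
Let $\Gamma$ be a finitely generated subgroup of $\GL_N(\CC)$ and let $n\ge2$. Then almost every word $w\in F_n$ has the following two properties:
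\begin{enumerate}
\item[\rm M1)] every solution of $w(x)=1$ in $\Gamma$ generates a virtually solvable subgroup;
\item[\rm M2)] for every $h\in\Gamma$, the solutions of $w(x)=h$ in $\Gamma$ that generate semisimple subgroups fall into finitely many classes under conjugation in $\GL_N(\CC)$.
\end{enumerate}
Suppose further that $\Gamma\le\Aut G$, where $G$ is a connected semisimple adjoint complex group. Then
\begin{enumerate}
\item[\rm M3)] for every $a\in\Gamma^n$ such that $\langle a\rangle\cap G$ is Zariski dense in $G$, there is a word $w\in F_n$ such that every solution of $w(x)=w(a)$ in $\Gamma$ has the form $a^g$ with $g\in G$.
\end{enumerate}
\end{MT}

No discreteness or rigidity of $\Gamma$ is assumed, and the generic set in M2) does not depend on $h$. Kozma and Lubotzky \cite{KL18} excluded representations of fixed degree for random groups with many relators, where already the complex solutions are absent. For one equation the complex solutions are plentiful (see Example \ref{ExC}, and the survey \cite{BG25} for the work of Becker, Breuillard and Varj\'u on them). So M2) is an arithmetic statement, in the spirit of Siegel's theorem on integral points.

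The main step of the proof is easiest to state for $\SL_N(\Z)$. Let $w_L$ be a product of $L$ random letters, let $\lambda$ denote the spectral radius, and let $\chi(x)$ be the Lyapunov exponent of a tuple $x$. For a fixed $x$ it is known that $L^{-1}\log\lambda(w_L(x))\to\chi(x)$; see \cite{AS21}. We show that for each $\eps>0$, with probability tending to one,
$$
\bigl|L^{-1}\log\lambda(w_L(x))-\chi(x)\bigr|\le\eps\log(2+\|x\|)
$$
\emph{for all Zariski dense $x\in \SL_N(\Z)^n$ simultaneously}. Indeed, a tuple violating this bound must cause cancellation in subwords of $w_L$ at every scale. Each such cancellation makes an integer polynomial unexpectedly small, and Liouville's inequality limits the number of times this can happen.

Section 2 contains examples and corollaries, and Section 3 contains the proof of the Main Theorem. The proof uses the anti-concentration theorem of Becker and Breuillard \cite{BB25}, and follows them in using heights to select an absolute value. Lemma \ref{Aval} is a form of the avalanche principle of Goldstein and Schlag \cite{GS01}. Lemma \ref{Runge} draws on Runge's method (see \cite{Lev08}) and on dimension counts in filtered spaces of polynomials, as in \cite{CZ04,BKMS15}. Exposing random words one at a time against chosen points is an idea used in \cite{KL18}.

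\medskip
We use the following notation. We write $x^g=g^{-1}xg$, also for tuples, and $F=F_n$; the derived subgroup of $F$ is $F'$. A tuple $x$ is identified with the homomorphism $u\mapsto u(x)$. A homomorphism to an algebraic group is \emph{dense} if its image is Zariski dense. For $z\in\Qb^k$, the symbol $\hgt(z)$ denotes the absolute logarithmic Weil height of $(1:z)$. Absolute values on number fields extend the standard ones on $\Q$. The norm of a matrix is the operator norm for the maximum norm on vectors.

\section{Examples and Corollaries}

The first three examples explain the hypotheses of M2).

\begin{Example}
Semisimplicity is needed. Let $g\in\SL_2(\Z)$ be hyperbolic. For any $w$, the equation $w(x)=1$ has infinitely many non-conjugate solutions $(g^{k_1},\dots,g^{k_n})$, since the exponents are subject to one linear condition.
\end{Example}

\begin{Example}
Some words must be excluded. Let $a=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $b=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. The pairs $(a,a^kb)$ generate $\SL_2(\Z)$ and give the same value to the word $x_1^{-1}x_2^{-1}x_1x_2$. They are not conjugate, because $\tr a^kb=k+2$.
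\end{Example}

\begin{Example}\label{ExC}
Finite generation is needed. Let $w\ne1$, and let $a$ freely generate a subgroup of $\SL_2(\CC)$. The variety $w(x)=w(a)$ has dimension at least $3(n-1)$ at $a$, and its points near $a$ are dense in $\SL_2$. The centralizer of $w(a)$ has dimension $1$. So these solutions form infinitely many conjugacy classes.
\end{Example}

\begin{Corollary}\label{OneRel}
Let $n\ge2$ and $N$ be fixed, and let $\mathcal O$ be the ring of integers of a number field. For almost every $w$, all images of $\langle x_1,\dots,x_n\mid w\rangle$ in $\GL_N(\mathcal O)$ are virtually solvable.
\end{Corollary}

\begin{proof}
The group $\GL_N(\mathcal O)$ is finitely generated, so M1) applies.
\end{proof}

By the results of Agol and Wise, a random one-relator group is linear over $\Z$ (see \cite[Section 4.5]{But16}). Corollary \ref{OneRel} shows that the least degree of a faithful integral representation tends to infinity in probability.

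In the rest of this section, $H$ is a non-trivial finitely generated subgroup of $\GL_N(\CC)$ without non-trivial finite or abelian normal subgroups.

\begin{Lemma}\label{Emb}
There is a connected semisimple adjoint group $G$ and an embedding $H\le\Aut G$ such that $H\cap G$ is Zariski dense in $G$.
\end{Lemma}

\begin{proof}
Let $M$ be the Zariski closure of $H$, and let $G$ be the quotient of $M^0$ by its largest solvable normal subgroup. Then $H$ acts on $G$, and $H\cap M^0$ has dense image in $G$. The kernel of the action is a virtually solvable normal subgroup of $H$. Its solvable radical is trivial, since $H$ has no non-trivial abelian normal subgroups. So the kernel is finite, and hence trivial.
\end{proof}

Fix such an embedding. Then M3) gives the following at once.

\begin{Corollary}\label{Test}
For every generating tuple $a$ of $H$ there is a word $w$ such that every solution of $w(x)=w(a)$ in $H$ has the form $a^g$ with $g\in G$. In particular, every endomorphism of $H$ fixing $w(a)$ is injective.
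\end{Corollary}

The next two corollaries follow by arguments of the kind used in \cite{MR14,KM17,Maz17,Bog19}.

\begin{Corollary}
Every system of equations with coefficients in $H$ and finitely many unknowns has the same solutions in $H$ as a single equation.
\end{Corollary}

\begin{proof}
Linear groups are equationally Noetherian \cite{BMR99}, so we may assume that the system is finite, say $r_1(z)=\dots=r_k(z)=1$. Let $a$ generate $H$, and apply Corollary \ref{Test} to the tuple $(a,1,\dots,1)$ with $k$ trivial entries. The required equation is $w(a,r_1(z),\dots,r_k(z))=w(a,1,\dots,1)$.
\end{proof}

\begin{Corollary}\label{VC}
Let $H$ be verbally closed in a group $K$.
\begin{enumerate}
\item[\rm1)] If $K$ is finitely generated, then there is a homomorphism $K\to H$ that is injective on $H$.
\item[\rm2)] If no element of $G$ conjugates $H$ to a proper subgroup of $H$ (for instance, if $H$ is co-Hopfian), then $H$ is algebraically closed in $K$. Thus such an $H$ is strongly verbally closed.
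\end{enumerate}
\end{Corollary}

\begin{proof}
Let $a$ generate $H$, and let $r_1,\dots,r_k$ be coefficient-free words such that the system $r_j(a,z)=1$ is solvable in $K$. With $w$ as in the preceding proof, the verbal equation
$$
w(x,r_1(x,z),\dots,r_k(x,z))=w(a,1,\dots,1)
$$
is solvable in $K$, hence in $H$. For a solution in $H$ we have $x=a^g$ and $r_j(a^g,z)=1$ for all $j$. In particular, $H^g\le H$. In case 2), $H^g=H$, and $z^{g^{-1}}$ solves the original system in $H$.

For 1), take a presentation of $K$ on finitely many generators that include $a$. Over $H$, its relations are equivalent to finitely many of them, $r_1,\dots,r_k$. So the solution above defines a homomorphism $K\to H$ whose restriction to $H$ is conjugation by $g$.
\end{proof}

Some restriction on normal subgroups is necessary here, since $\SL_{100}(\Z)$ is not strongly verbally closed \cite{DK23}. We do not know whether the additional hypothesis in 2) can be dropped, or whether the word in M3) can be chosen independently of $a$, as it can for free groups.

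\section{Proof of the Main Theorem}

\subsection{Random words and paths}

Let $w_L$ be a string of $L$ independent letters, each uniformly distributed on $x_1^{\pm1},\dots,x_n^{\pm1}$. An event holds \emph{with overwhelming probability} if it fails with probability $O(L^{-A})$ for every $A$.

\begin{Lemma}\label{Gen}
Let $W\subseteq F$. If $w_L\in W$ with overwhelming probability, then $W$ is generic and $W\cap F'\ne\varnothing$.
\end{Lemma}

\begin{proof}
The reduced length of $w_L$ moves by steps $\pm1$ and has positive drift. So, for some constant $C$, it reaches $k$ within $Ck$ steps with probability at least $1/2$. Hence for some $L\in[k,Ck]$ it equals $k$ with probability at least $1/(2Ck)$. Given its reduced length, $w_L$ is uniformly distributed. Thus $W$ is generic. For even $L$, the probability that $w_L\in F'$ is a return probability in $\Z^n$, of order $L^{-n/2}$. This gives the second assertion.
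\end{proof}

Fix a normal subgroup $F_0$ of finite index $\nu$ in $F$, and a basis of $F_0$. Put $Q=F/F_0$ and choose coset representatives $\bar q$, with $\bar1=1$. A \emph{path} is a pair $\gamma=(q,u)$, where $q\in Q$ and $u$ is a string of letters. We regard it as a path of length $|\gamma|=|u|$ from $q$ to $qu$ in the Cayley graph of $Q$. Its \emph{value} is $\bar q\,u\,\overline{qu}^{\,-1}\in F_0$. Values multiply under concatenation. For a homomorphism $y$ defined on $F_0$, we write $y(\gamma)$ for the image of the value of $\gamma$. A \emph{random path} has a prescribed initial vertex and independent uniform letters.

Fix also a non-trivial connected semisimple group $G\le\SL_r$, defined and split over $\Q$, and an integer $\delta$. A \emph{point} is a pair $P=(y,v)$, where $y\colon F_0\to G(\Qb)$ is dense, $[\Q(y):\Q]\le\delta$, and $v$ is an absolute value of $\Q(y)$. Norms and spectral radii at $P$ refer to $v$.

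Let $\cR$ consist of the representations $\Lambda^k$ $(0\le k\le r)$ and $\Lambda^2\Lambda^k$ $(0<k<r)$ of $G$, together with their irreducible constituents, all written over $\Q$. We abbreviate $\rho(y(\gamma))$ to $\rho(\gamma)$. Let $\xi\in\Qb^d$ list the entries of the matrices $\rho(\gamma)$ for all $\rho\in\cR$ and all paths of length one. Put
$$
T=T(P)=\delta\hgt(\xi)+\log d\ \ge1.
$$
Below, $c$ and $C$ denote positive constants that may change from line to line. \emph{They never depend on the point.} Clearly $c(1+\hgt(y))\le T\le C(1+\hgt(y))$, and
$$
0\le\log\|\rho(\gamma)^{\pm1}\|\le|\gamma|T,
$$
where the lower bound holds because $\det\rho=1$.

The \emph{weight} of a polynomial $f\in\Z[X_1,\dots,X_d]$ is the logarithm of the sum of the absolute values of its coefficients. We write $f(P)=f(\xi)$. If $f$ has degree at most $D$ and weight at most $B$, then $\hgt f(P)\le D\hgt(\xi)+B$. This gives Liouville's inequality:
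\begin{equation}\label{Liou}
f(P)=0\quad\text{or}\quad\bigl|\log|f(P)|_v\bigr|\le DT+\delta B.
\end{equation}

Let $a_q(\ell)=\EE\log\|\rho(\gamma)\|$ for a random path of length $\ell$ from $q$, and let $a(\ell)$ be the average of these numbers over $q$. The sequence $a(\ell)$ is subadditive. We put
$$
\chi_P(\rho)=\lim a(\ell)/\ell\in[0,T],\qquad\chi_P=\chi_P(\Lambda^1).
$$
For $\rho\in\cR$, the number $\log\|\rho(\gamma)\|$ differs by at most $C$ from the maximum of the corresponding numbers for the irreducible constituents of $\rho$, since the change of basis is a fixed rational matrix. So $\chi_P(\rho)$ is the largest of their exponents.

Our first goal is the following statement.

\begin{LLN}
Let $0<\eps<1$. With overwhelming probability, every point $P=(y,v)$ satisfies
$$
\Bigl|\frac1{\nu L}\log\lambda\bigl(y(w_L^{\nu})\bigr)-\chi_P\Bigr|\le\eps T(P).
$$
\end{LLN}

\subsection{Estimates at one point}

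We need the following result.

\begin{BB}[{\cite[Theorem 1.3]{BB25}}]
Let $G\le\GL_r(\CC)$ be connected and semisimple, and let $X_1,\dots,X_k$ be independent random elements of $G$. Put $\beta_i=1-\sup\PP(X_i\in gM)$, the supremum being over all cosets of proper algebraic subgroups. Then for every proper closed subvariety $V\subset G$,
$$
\PP(X_1\cdots X_k\in V)\le(1+\dim V)^{1/2}\deg(V)\,e^{-c(\beta_1+\dots+\beta_k)},
$$
where $c>0$ depends only on $r$.
\end{BB}

\begin{Lemma}\label{Anti}
Let $y\colon F_0\to G(\CC)$ be dense and let $V\subset G$ be a proper closed subvariety. A random path $\gamma$ of length $\ell$ satisfies $\PP(y(\gamma)\in V)\le C\deg(V)e^{-c\ell}$, with constants independent of $y$ and $V$.
\end{Lemma}

\begin{proof}
The elements of even length form a subgroup of index at most two in $F_0$. Represent its generators and the identity by closed paths at the vertex $1$ of a common even length $k_0$, adding backtracks if necessary. Fix $k\ge k_0+4\nu$. If two vertices are joined by a path of length $k$, then they are joined by a path of length $k-k_0$ through $1$, into which any of our closed paths can be inserted. Hence the images under $y$ of the paths of length $k$ between these vertices do not lie in a coset of a proper algebraic subgroup.

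Now condition on the vertices of $\gamma$ at the times divisible by $k$. The pieces of $\gamma$ become independent, and each piece of length $k$ has $\beta_i\ge(2n)^{-k}$. Apply the theorem.
\end{proof}

\begin{Lemma}\label{Mean}
Let $\rho\in\cR$ be irreducible, let $A$ be an invertible matrix over $\Q(y)$, and let $\gamma$ be a random path of length $\ell$. Then
$$
\bigl|\EE\log\|\rho(\gamma)\|-\ell\chi_P(\rho)\bigr|\le CT,\qquad
\EE\log\|A\rho(\gamma)\|\ge\log\|A\|+\ell\chi_P(\rho)-CT.
$$
\end{Lemma}

\begin{proof}
Put $s=\dim\rho$. For a second invertible matrix $B$ and $t\ge1$, consider the paths $\gamma'$ of length $t$ such that
\begin{equation}\label{Bad}
\|A\rho(\gamma')B\|<e^{-C_1tT}\|A\|\,\|B\|.
\end{equation}
Suppose that their matrices span the full matrix algebra. By Cramer's rule and \eqref{Liou}, each matrix unit $E_{ij}$ is a combination of $s^2$ of them with coefficients of absolute value at most $e^{CtT}$. For a large constant $C_1$, this contradicts $\max\|AE_{ij}B\|\ge s^{-2}\|A\|\|B\|$. So these matrices lie in a hyperplane. As $\rho(G)$ spans the matrix algebra, the hyperplane defines a proper subvariety of $G$ of bounded degree. By Lemma \ref{Anti}, a random $\gamma'$ satisfies \eqref{Bad} with probability at most $Ce^{-ct}$.

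For $t\le\ell$, write $\gamma=\gamma'\gamma''$ with $|\gamma'|=t$. Given the letters of $\gamma''$, there are at most $\nu$ possibilities for $B=\rho(\gamma'')$. Therefore the quantity
$$
\log\|A\|+\log\|\rho(\gamma)\|-\log\|A\rho(\gamma)\|\in[0,2\ell T]
$$
exceeds $(C_1+1)tT$ with probability at most $Ce^{-ct}$. So its expectation is at most $CT$.

It follows that $a(\ell+\ell')\ge a(\ell)+a(\ell')-CT$, whence $0\le a(\ell)-\ell\chi_P(\rho)\le CT$. It remains to check that $|a_q(\ell)-a_{q'}(\ell)|\le CT$. Run an infinite random path from $q$, and let $t$ be the time of its first visit to $q'$. The logarithms of the norms for the time intervals $[0,\ell]$ and $[t,t+\ell]$ differ by at most $2tT$, and $\EE t\le C$.
\end{proof}

\begin{Lemma}\label{LD}
For every $\eta>0$ there are $\kappa,c>0$ such that the following holds for all $\rho\in\cR$ and all sufficiently large $\ell$. Here $\gamma$ is a random path of length $\ell$.
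\begin{enumerate}
\item[\rm1)] With probability at least $1-e^{-c\ell}$, we have $\log\|\rho(\gamma)\|\le\ell(\chi_P(\rho)+\eta T)$ at all points $P$ simultaneously.
\item[\rm2)] At each given point $P$, we have $\log\|\rho(\gamma)\|\ge\ell(\chi_P(\rho)-\eta T)$ with probability at least $1-e^{-c\ell}$. This remains true if the letters in at most $\kappa\ell$ given positions are prescribed.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume that $\rho$ is irreducible. Choose $b$ with $C/b<\eta/4$, where $C$ is the constant of Lemma \ref{Mean}. Cut $\gamma$ into blocks of length $b$ and a shorter remainder; the remainder changes $\log\|\rho(\gamma)\|$ by at most $bT$.

1) Fix $\eta'>0$. By Azuma's inequality, the following holds outside an event of exponentially small probability: for each path $(q,u)$ of length $b$, the number of blocks equal to $(q,u)$ is within $\eta'\ell$ of $(2n)^{-b}$ times the number of blocks starting at $q$. This condition does not involve $P$. Under it, the sum of the logarithms of the norms of the blocks is at most
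$$
(\ell/b)\bigl(b\chi_P(\rho)+CT\bigr)+\eta'\ell\,\nu(2n)^b\,bT.
$$
Now take $\eta'$ small.

2) Appending a block changes the logarithm of the norm by at most $bT$ in absolute value. If the block has no prescribed letters, the conditional expectation of the change is at least $b\chi_P(\rho)-CT$, by Lemma \ref{Mean}. There are at most $\kappa\ell$ other blocks. Take $\kappa=\eta/(8b)$ and apply Azuma's inequality to the changes divided by $T$.
\end{proof}

\begin{Lemma}\label{Pos}
For every $u\in F_0$ and $\theta>0$ there is $\theta'>0$ such that, at any point, $\log\lambda(y(u))\ge\theta T$ implies $\chi_P\ge\theta'T$.
\end{Lemma}

\begin{proof}
Let $\rho$ be an irreducible constituent of $\Lambda^1$ containing the largest eigenvalue of $y(u)$. Fix a large $M$. Suppose that a path contains the closed path $(1,u^k)$. Then $\rho(y(u))^k=\rho(\gamma')^{-1}\rho(\gamma'')$ for two of its initial segments. Since $\|\rho(\gamma')^{-1}\|\le C\|\rho(\gamma')\|^{r-1}$, one of these segments has norm at least $e^{MT}$, provided that $k$ is large in terms of $M$ and $\theta$.

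Choose $\ell$ so that a random path of length $\ell$ from $1$ contains $(1,u^k)$ with probability at least $1/2$. Apply the second inequality of Lemma \ref{Mean} after the first initial segment of norm at least $e^{MT}$. As all norms are at least one, we get $a_1(\ell)\ge(M-C)T/2$. For large $M$, the first inequality of Lemma \ref{Mean} gives $\ell\chi_P(\rho)\ge T$.
\end{proof}

\subsection{Two deterministic lemmas}

\begin{Lemma}\label{Aval}
For every $s\ge2$ there is $c_s>0$ with the following property. Let $A_1,A_2,\dots$ be $s\times s$ matrices over a field with an absolute value, and let $\alpha_i,\theta,\omega$ be positive numbers such that
$$
\|A_i\|\le\alpha_i,\qquad\|\Lambda^2A_i\|\le\omega\alpha_i^2,\qquad
\|A_iA_{i+1}\|\ge\theta\alpha_i\alpha_{i+1},\qquad\omega\le c_s\theta^2.
$$
Then $\|A_1\cdots A_k\|\ge(c_s\theta)^k\alpha_1\cdots\alpha_k$ for all $k$.
\end{Lemma}

\begin{proof}
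For any matrices $X,Y,Z$, the expression $(XY)_{ij}(YZ)_{kl}-(XYZ)_{il}Y_{kj}$ is a sum of terms, each a product of an entry of $X$, a $2\times2$ minor of $Y$ and an entry of $Z$. Hence, for some $C=C(s)\ge1$,
$$
\|XY\|\,\|YZ\|\le C\bigl(\|XYZ\|\,\|Y\|+\|X\|\,\|\Lambda^2Y\|\,\|Z\|\bigr).
$$
Put $p_k=\|A_1\cdots A_k\|/(\alpha_1\cdots\alpha_k)$. Then $p_0=1$, $p_1\ge\theta$, and $\theta p_k\le C(p_{k+1}+\omega p_{k-1})$. With $c_s=1/(4C^2)$, induction gives $p_{k+1}\ge\theta p_k/(2C)$.
\end{proof}

The next lemma is the arithmetic core of the proof. Let $\cP_D$ be the space of polynomials of degree at most $D$ in $\Q[X_1,\dots,X_d]$. A subset $W$ of a set $U$ of points is a \emph{$D$-sample} of $U$ if every polynomial of $\cP_D$ that vanishes on $W$ vanishes on $U$. By linear algebra, every set has a $D$-sample with at most $\dim\cP_D$ elements.

\begin{Lemma}\label{Runge}
For every $0<\eta<1$ and every integer $R\ge2$ there is $C_0$ with the following property. Let $\ell$ be a sufficiently large integer, $m=\lceil C_0\log\ell\rceil$ and $D_*=2R^m\ell$. Let $U_0\supseteq U_1\supseteq\dots\supseteq U_m$ be sets of points with $T\ge\exp(\log^3\ell)$. Suppose that for each $j<m$ there are a $D_*$-sample $W_j$ of $U_j$, a positive integer $\ell_j\le R^j\ell$, a number $b_j\in[-1,1]$, and an integer polynomial $f_j$ of degree at most $\ell_j$ and weight at most $D_*^2$ such that
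$$
\log|f_j(P)|_v\ge(b_j+\eta)\ell_jT\ \text{ on }W_j,\qquad
\log|f_j(P)|_v\le b_j\ell_jT\ \text{ on }U_{j+1}.
$$
Then $U_m=\varnothing$.
\end{Lemma}

\begin{proof}
Suppose that $U_m\ne\varnothing$. Put $B_j=D_*^{\,3+(d+1)j}$. Then $\log B_m=O(\log^2\ell)$, so $\delta B_m<T$ on $U_0$ when $\ell$ is large. By \eqref{Liou}, for an integer polynomial $g\in\cP_D$ of weight at most $B_m$ and a point $P\in U_0$,
\begin{equation}\label{Van}
\log|g(P)|_v\le-(D+1)T\quad\Longrightarrow\quad g(P)=0.
\end{equation}

Let $V_j(D,a)\subseteq\cP_D$ be the span of the integer polynomials $g\in\cP_D$ of weight at most $B_j$ such that $\log|g(P)|_v\le aT(P)$ for all $P\in U_j$. Define $I_j(D)$ in the same way by the condition that $g$ vanishes on $U_j$. These spaces increase with $j$. Put
$$
\cH_j(D)=\codim I_j(D),\qquad\Phi_j(D)=\sum_{a=-2D}^{D-1}\codim V_j(D,a).
$$
We have $I_j(D)\subseteq V_j(D,a)$, with equality for $a\le-D-1$ by \eqref{Van}. Thus
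\begin{equation}\label{Phi}
D\,\cH_j(D)\le\Phi_j(D)\le3D\,\cH_j(D).
\end{equation}
Also $\cH_j(D)\ge1$, because $U_j\ne\varnothing$.

\smallskip
\emph{Step 1: two properties of $\cH_j$.} Identify $\cP_D$ with the space of forms of degree $D$ in $X_0,\dots,X_d$. Then $X_iI_j(D)\subseteq I_j(D+1)$ for all $i$. Fix a monomial order, and call a monomial of degree $D$ \emph{standard} if it is not the leading monomial of an element of $I_j(D)$. There are $\cH_j(D)$ standard monomials of degree $D$, and their divisors are standard.

Let $1\le E\le D$. A monomial of degree $D$ with exponents $\mu_i$ has a divisor of degree $E$ whose exponents are the numbers $E\mu_i/D$ rounded up or down. Each monomial of degree $E$ arises in this way from at most $(3D/E)^d$ monomials. Hence
\begin{equation}\label{H1}
\cH_j(D)\le(3D/E)^d\,\cH_j(E).
\end{equation}

Next, suppose that $\cH_j(D_1)<\binom{D_1+k}{k}$, where $1\le k\le d$. Then any $k+1$ variables support a non-standard monomial of degree $D_1$. So a standard monomial of any degree has at most $k$ exponents that are at least $D_1$. Counting such monomials gives
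\begin{equation}\label{H2}
\cH_j(D)\le(2D_1)^{d+1}(D+1)^{k-1}\le d!\,(2D_1)^{d+1}\binom{D+k-1}{k-1}\quad\text{for all }D.
\end{equation}

\smallskip
\emph{Step 2: there is $c=c(\eta,d)>0$ such that}
\begin{equation}\label{Dec}
\Phi_{j+1}(D)\le(1-c)\Phi_j(D)\quad\text{for }2R^j\ell\le D\le D_*.
\end{equation}
Put $k=\lfloor D/(2\ell_j)\rfloor$, $D'=k\ell_j\in[D/4,D/2]$, $f=f_j^k$ and $E=\lfloor\eta D/20\rfloor$. The weight of $f$ is at most $B_0$. Let $a$ be an integer with
$$
b_jD'+E\le a\le(b_j+\eta)D'-E-2.
$$
For large $\ell$ there are at least $\eta D/8$ such integers, and they all lie in $[-2D,D-1]$.

The product of $f$ and a monomial of degree at most $E$ has absolute value at most $e^{aT}$ on $U_{j+1}$. Hence $f\cP_E\subseteq V_{j+1}(D,a)$.

Now consider the space $J=\{g\in\cP_E: fg\in V_j(D,a)\}$. Choose a basis $\varphi_i$ of $V_j(D,a)$ among the polynomials in its definition. The equality $fg=\sum c_i\varphi_i$ is a system of at most $(D_*+1)^d$ linear equations in the $c_i$ and the coefficients of $g$. Its coefficients are integers bounded by $e^{B_j}$. By Cramer's rule, its solution space is spanned by integer solutions in which $g$ has weight at most $B_{j+1}$ and $\sum|c_i|\le e^{B_{j+1}}$. For such a solution, $\log|f(P)g(P)|_v\le(a+1)T$ on $U_j$. So on $W_j$ we have
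$$
\log|g(P)|_v\le(a+1)T-(b_j+\eta)D'T\le-(E+1)T.
$$
By \eqref{Van}, $g$ vanishes on $W_j$, and hence on $U_j$. Thus $J\subseteq I_{j+1}(E)$.

It follows that
$$
\dim V_{j+1}(D,a)-\dim V_j(D,a)\ge\dim\cP_E/J\ge\cH_{j+1}(E).
$$
Summing over $a$ gives $\Phi_j(D)-\Phi_{j+1}(D)\ge(\eta D/8)\cH_{j+1}(E)$. By \eqref{H1} and \eqref{Phi}, this is at least a constant multiple of $\Phi_{j+1}(D)$, which proves \eqref{Dec}.

\smallskip
\emph{Step 3: descent.} The implied constants in this step depend only on $d,\eta,R$. We claim that for $k=d,d-1,\dots,0$ there are $j=O(\log\ell)$ and $A=\ell^{O(1)}$ such that $\cH_j(D)\le A\binom{D+k}{k}$ for all $D$. For $k=d$, take $j=0$ and $A=1$.

Given $j$ and $A$ for some $k$, choose $t=O(\log\ell)$ with $3(1-c)^tA<1$, and put $D_1=2R^{j+t}\ell=\ell^{O(1)}$. By \eqref{Phi} and \eqref{Dec},
$$
\cH_{j+t}(D_1)\le3(1-c)^t\,\cH_j(D_1)<\binom{D_1+k}{k}.
$$
For $k\ge1$, \eqref{H2} gives the claim for $k-1$. For $k=0$ we get $\cH_{j+t}(D_1)=0$, a contradiction. All indices used are $O(\log\ell)$, so they are at most $m$ if $C_0$ is large enough.
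\end{proof}

\subsection{Proof of the Uniform Law of Large Numbers}

Put $\eta=\eps/(100r)$. Take $\kappa$ from Lemma \ref{LD}, and fix an integer $R\ge1+2/\kappa$. Let $\ell=4\lceil\log^3L\rceil$, and let $m$ and $D_*$ be as in Lemma \ref{Runge}. Then $m=O(\log\log L)$ and $D_*=(\log L)^{O(1)}$. We assume that $L$ is large; in particular, $\dim\cP_{D_*}\le L$ and $\exp(\log^3\ell)\le\sqrt L$.

Regard $w_L$ as a cyclic string. For $R^j\ell\le L$, a \emph{window of level $j$} is specified by an initial vertex and a cyclic interval of positions of length between $R^j\ell/2$ and $R^j\ell$. Reading $w_L$ on this interval gives a path $\gamma$. There are at most $\nu L^2$ windows of each level. For $\rho\in\cR$, call the window \emph{weak} at $P$ if
$$
\log\|\rho(\gamma)\|<|\gamma|\bigl(\chi_P(\rho)-4\eta T\bigr).
$$

\begin{Lemma}\label{Level}
With overwhelming probability, for every $\rho\in\cR$ and every point $P$ there is a level at which no window is weak at $P$.
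\end{Lemma}

\begin{proof}
Fix $\rho$ and put $s=\dim\rho$. First consider the points with $T<\sqrt L$. If $v$ is non-archimedean and $\xi$ is $v$-integral, then all norms equal one and no window is weak. The number of other points is at most $e^{C\sqrt L}$: this bounds the number of tuples of bounded degree and height $O(\sqrt L)$, and each tuple has $O(\sqrt L)$ remaining absolute values. Take a level with $L^{3/4}\le R^j\ell\le RL^{3/4}$. By Lemma \ref{LD}, the probability that a window of this level is weak at one of these points is at most $\nu L^2\exp(C\sqrt L-cL^{3/4})$.

Divide the points with $T\ge\sqrt L$ into boundedly many classes, each defined by a condition $\alpha T\le\chi_P(\rho)\le(\alpha+\eta)T$ with $0\le\alpha\le1$. Let $U_0$ be one class. To each subset $U\subseteq U_0$ assign, independently of $w_L$, a $D_*$-sample $W(U)$ with at most $L$ elements.

Fix $j<m$ and windows $\gamma_0,\dots,\gamma_j$ of levels $0,\dots,j$. Let $U_j$ be the set of points of $U_0$ at which $\gamma_0,\dots,\gamma_{j-1}$ are all weak. This set, and hence $W(U_j)$, depends only on the letters in these $j$ windows. The number of those letters is at most $R^j\ell/(R-1)\le\kappa|\gamma_j|$. Condition on them and apply assertion 2) of Lemma \ref{LD}. Outside an event of probability $Le^{-c\ell}$, we obtain
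\begin{equation}\label{Samp}
\log\|\rho(\gamma_j)\|\ge(\alpha-\eta)|\gamma_j|T\quad\text{on }W(U_j).
\end{equation}
The number of sequences of windows is at most $m(\nu L^2)^m=\exp O(\log L\log\log L)$, while $\ell\ge\log^3L$. So, with overwhelming probability, \eqref{Samp} holds for all sequences. Assume that it does.

Suppose that a point of $U_0$ has weak windows $\gamma_0,\dots,\gamma_{m-1}$ of all levels below $m$. They define sets $U_0\supseteq\dots\supseteq U_m\ne\varnothing$. Put $\ell_j=|\gamma_j|$ and $W_j=W(U_j)$. By the definition of weakness,
\begin{equation}\label{Weak}
\log\|\rho(\gamma_j)\|\le(\alpha-3\eta)\ell_jT\quad\text{on }U_{j+1}.
\end{equation}
The entries $g_1,\dots,g_{s^2}$ of $\rho(\gamma_j)$ are integer polynomials in $\xi$ of degree $\ell_j$ and weight $O(\ell_j)$. Consider the polynomials $\sum_it^{i-1}g_i$ for integers $1\le t\le s^2L$. Inverting a Vandermonde matrix shows that, at each point, fewer than $s^2$ of them have absolute value below $L^{-C}\max_i|g_i(P)|_v$. So one of them, say $f_j$, has absolute value at least $L^{-C}\max_i|g_i(P)|_v$ at every point of $W_j$. At all points its absolute value is at most $L^C\max_i|g_i(P)|_v$.

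The factors $L^{\pm C}$ are negligible compared with $e^{\eta\ell_jT/2}$. Hence \eqref{Samp} and \eqref{Weak} give the hypotheses of Lemma \ref{Runge} with $b_j=\alpha-5\eta/2$. That lemma says that $U_m=\varnothing$, a contradiction.
\end{proof}

Assume that the conclusion of Lemma \ref{Level} holds. By assertion 1) of Lemma \ref{LD}, we may also assume that
\begin{equation}\label{Up}
\log\|\rho(\gamma)\|\le|\gamma|(\chi_P(\rho)+\eta T)
\end{equation}
for all points, all $\rho\in\cR$, and all paths read on cyclic intervals of $w_L$ of length between $\ell/4$ and $L$. Applying \eqref{Up} to the $\nu$ consecutive parts of the path $(1,w_L^\nu)$ gives the required upper bound for $\lambda(y(w_L^\nu))$.

The lower bound is trivial if $\chi_P\le\eps T$, since $\lambda\ge1$. Let $\chi_P>\eps T$. The numbers $\chi_i=\chi_P(\Lambda^i)-\chi_P(\Lambda^{i-1})$, $1\le i\le r$, have sum zero, and $\chi_1=\chi_P$. So there is a least $k$ with $\chi_k-\chi_{k+1}\ge\eps T/(2r)$. For $\rho=\Lambda^k$ we have
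$$
\chi_P(\rho)\ge k(\chi_P-\eps T/2),\qquad\chi_P(\Lambda^2\rho)\le2\chi_P(\rho)-\eps T/(2r).
$$
The second inequality holds because, by the Cartan decomposition, $\|\Lambda^2\Lambda^kg\|$ and $\|\Lambda^{k-1}g\|\,\|\Lambda^{k+1}g\|$ agree up to a bounded factor.

Choose a level $j$ without weak windows for $\rho$ and $P$, and put $b=R^j\ell/4$. Cut $w_L$ into blocks of lengths between $b$ and $2b$. This cuts the infinite path $(1,w_Lw_L\cdots)$ into paths $\gamma_1,\gamma_2,\dots$, any two consecutive ones forming a window of level $j$. By \eqref{Up}, Lemma \ref{Aval} applies to $A_i=\rho(\gamma_i)$ with
$$
\alpha_i=e^{|\gamma_i|(\chi_P(\rho)+\eta T)},\qquad\theta=e^{-20\eta bT},\qquad\omega=e^{-50\eta bT},
$$
since $b$ is large. The formula $\lambda(g)=\lim\|g^i\|^{1/i}$ now gives
$$
\log\lambda\bigl(\rho(y(w_L^\nu))\bigr)\ge\nu L\bigl(\chi_P(\rho)-21\eta T\bigr).
$$
As $\lambda(\Lambda^kg)\le\lambda(g)^k$, we conclude that $\log\lambda(y(w_L^\nu))\ge\nu L(\chi_P-\eps T)$. \qed

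\subsection{From heights to finiteness}

Let $\Gamma\le\GL_N(\CC)$ be finitely generated. By Noether normalization, the entries of its elements are integral over a ring $\cA=\Z[1/M_0][t]\subset\CC$, where $t=(t_1,\dots,t_k)$ is algebraically independent (possibly $k=0$). Let $\bar\cA$ be the integral closure of $\cA$ in $\CC$. Minimal polynomials over $\Q(t)$ of elements of $\bar\cA$ have coefficients in $\cA$. The eigenvalues of any one element of $\Gamma$ are units of $\bar\cA$ and generate an extension of $\Q(t)$ of degree at most some $\delta_0=\delta_0(\Gamma)$.

A \emph{specialization} is a ring homomorphism $\sigma\colon\bar\cA\to\Qb$ with $\sigma(t)\in\Z^k$. Every element of $\Z^k$ occurs as $\sigma(t)$. Put $|\sigma|=\log(3+\sum|\sigma(t_i)|)$. An element $\alpha\in\bar\cA$ has \emph{size at most $B$} if $\hgt(\sigma\alpha)\le B|\sigma|$ for all $\sigma$. Every element has finite size. Since eigenvalues are bounded by norms at each absolute value, the eigenvalues of a product of $L$ matrices from a fixed finite subset of $\Gamma$ have size $O(L)$.

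From now on in this subsection, $G$ is a simple adjoint group in its adjoint representation. By \cite{Pr76}, there is a finite set $\Sigma\subset F_0$ such that each function $y\mapsto\tr y(u)$, $u\in F_0$, on $\mathrm{Hom}(F_0,G)$ is a polynomial over $\Q$ in
$$
\tau(y)=(\tr y(u))_{u\in\Sigma}.
$$
A dense $y$ is an irreducible representation, so $\tau(y)$ determines it up to conjugation in $\GL_r$, and hence up to an automorphism of $G$. Let $\cY$ be the set of dense $y\colon F_0\to G(\CC)$ such that the coordinates of $\tau(y)$ lie in $\bar\cA$ and have degree at most $\delta_0$ over $\Q(t)$.

\begin{Lemma}\label{Fin}
There are finite sets $\cY(B)\subseteq\cY$, $B>0$, independent of $L$, such that the following holds with overwhelming probability. For all $B>0$ and $y\in\cY$, if the eigenvalues of $y(w_L^\nu)$ have size at most $BL$, then $y$ differs from an element of $\cY(B)$ by an automorphism of $G$.
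\end{Lemma}

\begin{proof}
By Jordan's theorem, there is $J$ such that the $J$th powers in any finite subgroup of $G$ commute. The Lie algebra of a closed subgroup is invariant under that subgroup. So $y$ is dense if and only if the $J$th powers in its image generate an absolutely irreducible group. Thus density is an open condition defined over $\Q$, and the image $Y$ of the dense homomorphisms under $\tau$ is constructible over $\Q$.

Each $z\in Y(\Qb)$ equals $\tau(y_z)$ for a dense $y_z$ with
$$
[\Q(y_z):\Q(z)]\le C,\qquad\hgt(y_z)\le C(1+\hgt(z)).
$$
Indeed, a closed point of the fibre over the generic point of a component of $\overline Y$ spreads out to a finite cover of an open part of that component. There the coordinates of $y_z$ satisfy monic equations whose coefficients are fixed regular functions of $z$. Noetherian induction deals with the rest of $Y$.

Suppose that the coordinates of $z$ have degree at most $\delta_0$ and are integral over $\Z[1/M_0]$. Then the degree of $y_z$ is at most a constant, which we take as $\delta$. Only the absolute values above $\infty$ and the prime divisors of $M_0$ contribute to $\hgt(z)$. Hence, if $\hgt(z)\ge C$, there are $v$ and $u\in\Sigma$ with $\log|\tr y_z(u)|_v\ge c\hgt(z)$, and so $\log\lambda(y_z(u))\ge cT$ at the point $P=(y_z,v)$. By Lemma \ref{Pos}, $\chi_P\ge\theta'T$ for a constant $\theta'\in(0,1)$.

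Assume that $w_L$ satisfies the Uniform Law of Large Numbers with $\eps=\theta'/2$. Then $\log\lambda(y_z(w_L^\nu))\ge cL\hgt(z)$ at $P$. The eigenvalues have bounded degree, so one of them has height at least $cL\hgt(z)$. Thus, whether or not $\hgt(z)$ is large,
\begin{equation}\label{Ht}
\hgt(z)\le C+\frac CL\max\{\hgt(\alpha):\alpha\text{ is an eigenvalue of }y_z(w_L^\nu)\}.
\end{equation}

Now let $y\in\cY$ and $B$ be as in the statement, and put $z=\tau(y)$. Write $Y$ as a finite union of sets, each given by polynomial equations and one inequation $\Delta\ne0$, all with integer coefficients. Take a set containing $z$. Let $p\in\cA\setminus\{0\}$ be the constant term of the minimal polynomial of $\Delta(z)$. If $\sigma(p)\ne0$, then $\sigma z\in Y(\Qb)$. The characteristic polynomial of $y_{\sigma z}(w_L^\nu)$ is the image under $\sigma$ of that of $y(w_L^\nu)$, because its coefficients are polynomials in $\tau$. So \eqref{Ht} gives
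\begin{equation}\label{Sp}
\hgt(\sigma z)\le C(1+B)|\sigma|\quad\text{whenever }\sigma(p)\ne0.
\end{equation}

This condition does not involve $L$. It remains to show that only finitely many $z\in\tau(\cY)$ satisfy it. Let $f\in\cA$ be either $p$ or a coefficient of the minimal polynomial of a coordinate of $z$. Composing a specialization with an automorphism of $\bar\cA$ over $\cA$ gives a specialization. Hence \eqref{Sp} bounds the specializations of all conjugates of $z$, and
$$
\hgt(f(a))\le D\log\Bigl(3+\sum|a_i|\Bigr)\quad\text{for all }a\in\Z^k\text{ with }p(a)\ne0,
$$
where the integer $D$ depends on $B$ but not on $z$. Restricting to a ray on which the leading forms of $f$ and $p$ do not vanish, we get $\deg f\le D$. In particular, $\deg p\le D$.

Put $\Omega=\{a\in\{0,\dots,2D\}^k:p(a)\ne0\}$. A polynomial of degree at most $D$ that vanishes on $\Omega$ is zero, since its product with $p$ vanishes on the whole box. So $f$ is determined by $\Omega$ and by its values on $\Omega$, which are rational numbers of bounded height. This leaves finitely many possibilities for $f$, and hence for $z$.
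\end{proof}

\subsection{End of the proof}

The group $\Gamma$ has a normal subgroup $\Gamma_0$ of finite index in which the eigenvalues of each element generate a torsion-free group \cite[Theorem 6.11]{Rag72}. Then every cyclic subgroup of $\Gamma_0$, and hence every subgroup of $\Gamma_0$, has connected Zariski closure.

For $x\in\Gamma^n$, let $F_0$ be the kernel of the induced map $F\to\Gamma/\Gamma_0$. The Zariski closure $M_x$ of $x(F_0)$ is the identity component of the closure of $\langle x\rangle$. Let $\pi\colon M_x\to G_1$ be an epimorphism onto a simple adjoint group. We call the dense homomorphism $y=\pi\circ x|_{F_0}$ a \emph{factor} of $x$. The Lie algebra of $G_1$ is a subquotient of the $M_x$-module $\mathfrak{gl}_N$. So the eigenvalues of $y(u)$ are ratios of eigenvalues of $u(x)$, and $y$ belongs to the set $\cY$ for $G_1$. There are finitely many possibilities for $F_0$ and for the type of $G_1$. We assume that $w=w_L$ satisfies Lemma \ref{Fin} for all of them. By Lemma \ref{Gen}, it suffices to prove M1) and M2) with overwhelming probability.

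\begin{proof}[Proof of M1)]
Suppose that $w(x)=1$ and $\langle x\rangle$ is not virtually solvable. Then $w\in F_0$, and $x$ has a factor $y$ with $y(w)=1$. By Lemma \ref{Fin}, some member of the finite set $\cY(1)$ is trivial on the path $(1,w)$. By Lemma \ref{Anti}, this has exponentially small probability.
\end{proof}

\begin{proof}[Proof of M2)]
Let $w(x)=h$. For every factor $y$ of $x$, the eigenvalues of $y(w^\nu)$ are ratios of eigenvalues of $h^\nu$, so their sizes are bounded in terms of $h$. By Lemma \ref{Fin}, there are finitely many possible factors up to automorphisms, and hence up to conjugacy.

Suppose that $M_x$ is semisimple. There are finitely many conjugacy classes of connected semisimple subgroups of $\GL_N(\CC)$, so we may fix $M_x=M$, as well as $F_0$. The quotient of $M$ by its finite centre is a product of simple adjoint groups. So there are finitely many possibilities, up to conjugacy, for the homomorphism from $F_0$ to this quotient, and each has finitely many lifts to $M$. Finally, the representation $x$ of $F$ is completely reducible, and its irreducible constituents occur in the representation induced from $x|_{F_0}$. This leaves finitely many isomorphism classes of representations $x$.
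\end{proof}

\begin{proof}[Proof of M3)]
First suppose that $G$ is simple, $\Gamma\le G$, and all subgroups of $\Gamma$ have connected Zariski closure. We use the adjoint representation of $G$ and take $F_0=F$. We claim that, with overwhelming probability, $w(a)$ is not unipotent and every solution of $w(x)=w(a)$ generating a non-solvable group is conjugate to $a$ in $G$.

The first assertion follows from Lemma \ref{Anti}. Let $x$ be a non-solvable solution, and let $y=\pi\circ x\colon F\to G_1$ be a factor. The Lie algebra of $G_1$ is a subquotient of that of $G$, so the characteristic polynomial of $y(w)$ divides that of $w(a)$. Its roots therefore have size at most $BL$, where $B$ depends only on $a$. After changing $\pi$ by an automorphism, we may assume that $y$ belongs to the finite set $\cY(B)$.

For each $y\in\cY(B)$, Goursat's lemma shows that the closure of the image of $(a,y)$ is either $G\times G_1$ or the graph of an isomorphism. In the first case, the divisibility above defines a proper closed subvariety of $G\times G_1$, and Lemma \ref{Anti} excludes it with overwhelming probability. In the second case, $\dim M_x\ge\dim G$. Then $M_x=G$, the map $\pi$ is an isomorphism, and $x=\varphi(a)$ for some $\varphi\in\Aut G$ fixing $w(a)$.

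If $\varphi$ is outer, it moves some irreducible character $\psi$ of $G$, and $w(a)$ lies in the proper subvariety $\{g:\psi(\varphi(g))=\psi(g)\}$. One such subvariety serves for each of the finitely many outer classes. Lemma \ref{Anti} excludes them too, and the claim follows.

If $w$ has the properties in the claim and also lies in $F'$, then there are no solvable solutions, since for these $w(x)$ is unipotent by the Lie--Kolchin theorem.

Now consider the general case. Choose $\Gamma_0$ as above and inside $G$. Let $F_1$ be the intersection of the kernels of all homomorphisms $F\to\Gamma/\Gamma_0$. It is a normal subgroup of finite index, and so a free group of finite rank at least two. For each simple factor of $G$, apply the claim to $F_1$, to the projection of $\Gamma_0$, and to the projection of $a|_{F_1}$, which is dense. By Lemma \ref{Gen}, there is a word $w\in F_1'$ suitable for all the factors.

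Let $x\in\Gamma^n$ and $w(x)=w(a)$. Since $x(F_1)\le\Gamma_0$, there is $g\in G$ such that $u(x)=u(a)^g$ for all $u\in F_1$. As $F_1$ is normal in $F$, the elements $x_i$ and $a_i^g$ of $\Aut G$ act in the same way by conjugation on the dense subgroup $x(F_1)$ of $G$. Therefore $x_i=a_i^g$ for all $i$.
\end{proof}

\begin{thebibliography}{BKMS15}

\bibitem[AS21]{AS21} R. Aoun, C. Sert, \emph{Law of large numbers for the spectral radius of random matrix products}, Amer. J. Math. 143 (2021); arXiv:1908.07469.

\bibitem[BMR99]{BMR99} G. Baumslag, A. Myasnikov, V. Remeslennikov, \emph{Algebraic geometry over groups I. Algebraic sets and ideal theory}, J. Algebra 219 (1999).

\bibitem[BB25]{BB25} O. Becker, E. Breuillard, \emph{Uniform spectral gaps, non-abelian Littlewood--Offord and anti-concentration for random walks}, arXiv:2512.15364.

\bibitem[Bog18]{Bog18} O. Bogopolski, \emph{Equations in acylindrically hyperbolic groups and verbal closedness}, arXiv:1805.08071.

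\bibitem[Bog19]{Bog19} O. Bogopolski, \emph{On finite systems of equations in acylindrically hyperbolic groups}, arXiv:1903.10906.

\bibitem[BKMS15]{BKMS15} S. Boucksom, A. K\"uronya, C. Maclean, T. Szemberg, \emph{Vanishing sequences and Okounkov bodies}, Math. Ann. 361 (2015).

\bibitem[BG25]{BG25} E. Breuillard, I. Glazer, \emph{Word maps and random words}, arXiv:2502.00417.

\bibitem[But16]{But16} J. O. Button, \emph{Minimal dimension faithful linear representations of common finitely presented groups}, arXiv:1610.03712.

\bibitem[CZ04]{CZ04} P. Corvaja, U. Zannier, \emph{On a general Thue's equation}, Amer. J. Math. 126 (2004).

\bibitem[DK23]{DK23} F. D. Denissov, A. A. Klyachko, \emph{The centre of a finitely generated strongly verbally closed group is almost always pure}, arXiv:2308.06837.

\bibitem[GS01]{GS01} M. Goldstein, W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).

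\bibitem[Iv98]{Iv98} S. V. Ivanov, \emph{On certain elements of free groups}, J. Algebra 204 (1998).

\bibitem[KM17]{KM17} A. A. Klyachko, A. M. Mazhuga, \emph{Verbally closed virtually free subgroups}, arXiv:1702.07761.

\bibitem[KL18]{KL18} G. Kozma, A. Lubotzky, \emph{Linear representations of random groups}, arXiv:1810.01529.

\bibitem[Lee02]{Lee02} D. Lee, \emph{On certain C-test words for free groups}, J. Algebra 247 (2002); arXiv:math/0103108.

\bibitem[Lev08]{Lev08} A. Levin, \emph{Variations on a theme of Runge: effective determination of integral points on certain varieties}, J. Th\'eor. Nombres Bordeaux 20 (2008).

\bibitem[Maz17]{Maz17} A. M. Mazhuga, \emph{Strongly verbally closed groups}, arXiv:1707.02464.

\bibitem[MR14]{MR14} A. Myasnikov, V. Roman'kov, \emph{Verbally closed subgroups of free groups}, J. Group Theory 17 (2014); arXiv:1201.0497.

\bibitem[Pr76]{Pr76} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

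\bibitem[Rag72]{Rag72} M. S. Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\end{thebibliography}

\end{document}
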